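\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccot}{arccot}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}

\title[The dHYM equation and the regularity of weak solutions]{The Deformed Hermitian--Yang--Mills Equation, the $\Upsilon$-Cones, and the Regularity of Weak Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\omega)$ be a K\"ahler manifold of complex dimension $n$. We prove that every $C^1$ viscosity solution of the deformed Hermitian--Yang--Mills equation with critical or supercritical phase is smooth. The estimates are local and require no subsolution, and Lipschitz regularity is not enough. We also find the exact regularity threshold of every general inverse $\sigma_k$ equation with strictly right-Noetherian polynomial. It is $C^{1,(\nu-1)/(\nu+1)}$, where $\nu$ is the largest number of $\Upsilon$-cones whose boundaries meet the diagonal at one point. For the complex Monge--Amp\`ere equation this is Pogorelov's exponent $1-2/n$, and for the complex $k$-Hessian equation the same method gives $1-2/k$.
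\end{abstract}
\maketitle

\section{Introduction}

The deformed Hermitian--Yang--Mills (dHYM) equation comes from mirror symmetry. It describes supersymmetric branes in the work of Mari\~no--Minasian--Moore--Strominger \cite{MMMS}, and Leung--Yau--Zaslow \cite{LYZ} identified it as the semi-flat mirror of the special Lagrangian equation. Let $(M,\omega)$ be a K\"ahler manifold of dimension $n\ge2$, not necessarily compact, and let $\chi$ be a smooth real $(1,1)$-form. Write $\chi_u=\chi+\ddb u$, and let $\lambda=(\lambda_1,\dots,\lambda_n)$ be the eigenvalues of $\omega^{-1}\chi_u$. The dHYM equation is
\begin{equation}\label{dhym}
\sum_{i=1}^n\arctan\lambda_i=\theta .
\end{equation}
The phase $\theta$ is critical if it equals $(n-2)\pi/2$ and supercritical if it is larger.

On compact manifolds the supercritical existence theory, begun by Jacob--Yau \cite{JY}, is now well understood. Collins--Jacob--Yau \cite{CJY} derived a priori estimates from a $C$-subsolution in the sense of \cite{Gu,Sz}, under an extra condition on its phase. Pingali \cite{Pi} removed this condition in dimension three. Lin \cite{Lin1} did so in dimension four by deforming \eqref{dhym} through general inverse $\sigma_k$ equations, and he later treated that class of equations in all dimensions \cite{Lin2,Lin3}. Chen \cite{Ch} and Chu--Lee--Takahashi \cite{CLT} characterized solvability by intersection numbers. Recent extensions include \cite{CNX,FLZZ,FM2}, and Fu--Yau--Zhang \cite{FYZ} reached the critical phase.

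At the boundary of the numerical criterion, or on a domain with continuous boundary data, one has only weak solutions \cite{Mu,HL,DDT}. The partial regularity theorems in the degenerate case, such as \cite{FYZZ,FM1}, again rely on a global subsolution, now allowed to have poles. This leaves a basic local question: \emph{when is a weak solution smooth?} For the real special Lagrangian equation, Wang--Yuan \cite{WY2} proved an unconditional interior estimate at critical and supercritical phases. No such estimate holds for \eqref{dhym}. Our first theorem identifies exactly what has to be assumed.

\begin{thm}\label{A}
Let $\theta$ be a smooth function with values in $\bigl((n-2)\pi/2,\,n\pi/2\bigr)$, or the constant $(n-2)\pi/2$.
\begin{enumerate}
\item[(a)] Every $C^1$ viscosity solution $u$ of \eqref{dhym} is smooth. On a compact set, all derivatives of $u$ are bounded in terms of $\omega,\chi,\theta$, $\sup|u|$ and the modulus of continuity of $du$ on a neighborhood.
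\item[(b)] For every constant $\theta\in[(n-2)\pi/2,\,n\pi/2)$, apart from the linear case $n=2$, $\theta=0$, there is a locally Lipschitz viscosity solution on $\C^n$ which is not $C^1$.
\end{enumerate}
\end{thm}

In particular, a class on a compact manifold that fails the numerical criterion contains no $C^1$ viscosity solution. The restriction on the phase is natural, since the real equation has singular $C^{1,\alpha}$ solutions at subcritical phases \cite{NV,WY1}.

Next we consider the general inverse $\sigma_k$ equations
\begin{equation}\label{gis}
f(\lambda):=\lambda_1\cdots\lambda_n-\sum_{k=0}^{n-1}c_k\sigma_k(\lambda)=0,\qquad c_k\in\R .
\end{equation}
Let $p(x)=f(x,\dots,x)$. Following \cite{Lin2}, $p$ is \emph{strictly right-Noetherian} if each derivative $p^{(k)}$, $0\le k\le n-1$, has a real root and the largest roots $x_k$ satisfy
\begin{equation}\label{roots}
x_0>x_1\ge x_2\ge\dots\ge x_{n-1}.
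\end{equation}
The equation is then considered on its top branch, described in Section~\ref{s:ups}. Let $\nu$ be the largest number of equal entries in the list $x_1,\dots,x_{n-1}$.

For $0\le\alpha<1$, let $c^{1,\alpha}$ be the space of functions that are locally limits of smooth functions in the $C^{1,\alpha}$ norm, where $C^{1,0}=C^1$. Thus $c^{1,0}=C^1$, and $c^{1,\alpha}$ contains $C^{1,\alpha'}$ for every $\alpha'>\alpha$.

\begin{thm}\label{B}
Assume \eqref{roots} and put $\alpha=(\nu-1)/(\nu+1)$.
\begin{enumerate}
\item[(a)] Every viscosity solution of \eqref{gis} of class $c^{1,\alpha}$ is smooth.
\item[(b)] On a ball in $\C^n$ there is a viscosity solution which is not smooth, but is $C^{1,\alpha}$ if $\nu\ge2$ and Lipschitz if $\nu=1$.
\end{enumerate}
\end{thm}

For example, $\nu=1$ for the $J$-equation, $\nu=n-1$ for the Monge--Amp\`ere equation, and $\nu=\max(1,n-l-1)$ for $\sigma_n/\sigma_l=1$.

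\begin{thm}\label{C}
Let $2\le k\le n$ and let $\psi>0$ be smooth. Every admissible viscosity solution of $\sigma_k(\lambda)=\psi$ of class $c^{1,1-2/k}$ is smooth. In particular, a $C^{1,\alpha}$ solution of the complex Monge--Amp\`ere equation with smooth positive right side is smooth if $\alpha>1-2/n$.
\end{thm}

The exponent is optimal by the examples of B\l ocki \cite{Bl} and He \cite{He}. For real Monge--Amp\`ere and Hessian equations, regularity above this exponent is due to Urbas \cite{U1,U2}. The closest complex results known to us concern the Monge--Amp\`ere equation. B\l ocki--Dinew \cite{BD} assume $u\in W^{2,p}$ with $p>n(n-1)$, Y.~Wang \cite{Wa} assumes a bounded Laplacian, and Li--Li--Zhang \cite{LLZ} assume $u\in C^{1,\alpha}$ with $\alpha$ close to $1$.

Rescaling gives a Liouville theorem with no hypothesis on second derivatives.

\begin{cor}\label{D}
Let $u$ be a viscosity solution of \eqref{dhym} on flat $\C^n$, with $\chi=0$ and constant $\theta\ge(n-2)\pi/2$. If $[du]_{C^\alpha(B_R)}\le CR^{1-\alpha}$ for some $\alpha\in(0,1)$ and all $R\ge1$, then $u$ is a polynomial of degree at most two.
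\end{cor}

Here is the idea of the proofs. A solution produces its own $C$-subsolutions. Let $u_\tau$ be the heat flow of $u$ at time $\tau$. By convexity of the level set, $u_\tau$ is almost a subsolution, and its complex Hessian has some finite size $\Lambda$. Suppose that the ellipticity ratio of the equation grows like $|\lambda|^q$. Then $u_\tau$ is a $C$-subsolution with margin $\Lambda^{1-q}$. This margin dominates $|u_\tau-u|$ when $u\in c^{1,1-2/q}$, and $u_\tau$ can then serve as a local barrier at much smaller scales. For \eqref{gis} we show that $q=\nu+1$. This is a quantitative form of the inclusion of the solution set in the first $\Upsilon$-cone.

Several ingredients have earlier sources. The substitute $(u_t-u)/t$ for the Laplacian goes back to Bedford--Taylor \cite{BT} and is used in \cite{BD}. Optimizing over the scale is in the spirit of Demailly's regularization \cite{De} and of Ishii--Lions \cite{IL}. The way a $C$-subsolution controls the linearized operator follows \cite{Gu,Sz}. The singular solutions generalize those of Pogorelov, B\l ocki and He; see also Lu \cite{Lu} for real Hessian quotients.

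The paper is organized as follows. Section~2 introduces the structure conditions, the $\Upsilon$-cones and the heat flow. Section~3 computes $q$ for each equation. Section~4 contains the a priori estimates. Section~5 proves the theorems and constructs the singular solutions.

\section{Preliminaries}

\subsection{Symmetric Functions and Viscosity Solutions}
Write $\one=(1,\dots,1)$, and let $I$ be a compact interval, possibly a point.

\begin{defi}\label{def}
Let $q\ge2$. Let $F(\lambda,s)$ be a smooth concave function on $\R^n\times I$, symmetric in $\lambda$. We call $F$ \emph{elliptic of order $q$} if there are constants $c,C>0$ and a closed convex symmetric cone $\Gamma$, containing the positive orthant, such that
\begin{enumerate}
\item[(F1)] $F(\lambda+t\one,s)=F(\lambda,s)+t$ and $|\partial_sF|\le C$;
\item[(F2)] if $F(\lambda,s)\ge0$, then $\lambda+C\one\in\Gamma$;
\item[(F3)] if $F(\lambda,s)=0$, then $\sum_iF_i(\lambda,s)e_i\ge c(1+|\lambda|)^{-q}|e|$ for all $e\in\Gamma$.
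\end{enumerate}
\end{defi}

We regard $F$ as a function of a Hermitian matrix $A$ through its eigenvalues. We write $E\in\Gamma$ when the eigenvalues of $E$ lie in $\Gamma$, and $\one$ also denotes the identity matrix.

\begin{lem}\label{mat}
The function $F(A,s)$ is smooth and concave. Its derivative $DF$ in $A$ is positive definite with trace one. Moreover,
\begin{gather}
DF(A,s)(E)\ge c(1+|A|)^{-q}|E|\quad\text{for all $A$ and all }E\in\Gamma,\label{ell}\\
|A|\le C(\tr A+C)\quad\text{if }F(A,s)\ge0.\label{trace}
\end{gather}
\end{lem}

\begin{proof}
Smoothness and concavity are standard for symmetric functions of eigenvalues. By (F1), the gradient of $F$ at $\lambda$ equals its gradient at the zero $\lambda-F(\lambda,s)\one$, and $\sum F_i=1$. Hence $F_i>0$ and $|F(\lambda,s)|\le C+|\lambda|$. So (F3) holds at every $\lambda$, with a smaller $c$. At $\lambda=0$ it gives $|e|\le C\sum e_i$ on $\Gamma$, and \eqref{trace} follows from (F2).

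For \eqref{ell}, diagonalize $A$, so that $DF(E)=\sum F_iE_{i\bar i}$. The diagonal of $E$ is a convex combination of permutations of its eigenvalues. It therefore lies in $\Gamma$, and its length is at least $c\tr E\ge c'|E|$.
\end{proof}

Given a smooth function $h\colon M\to I$, we study the equation
\begin{equation}\label{eq}
F(\omega^{-1}\chi_u,h)=0 .
\end{equation}
A continuous function $u$ is a \emph{viscosity solution} if $F(\omega^{-1}\chi_\phi,h)\ge0$ at every point where a smooth $\phi$ touches $u$ from above, and $F(\omega^{-1}\chi_\phi,h)\le0$ at every point where a smooth $\phi$ touches $u$ from below. This notion depends only on the sign of $F$.

\subsection{$\Upsilon$-cones and the Positivstellensatz}\label{s:ups}
Let $f$ be as in \eqref{gis}. For $J\subset\{1,\dots,n\}$, let $f_J$ be the derivative of $f$ in the variables indexed by $J$. Set
\[
\Upsilon_k=\{\lambda:\ f_J(\lambda)>0\text{ for all }|J|\ge k\},\qquad 0\le k\le n-1 .
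\]
Since $f$ is affine in each variable, $\Upsilon_k$ is preserved when a coordinate is increased. Also $\Upsilon_{n-1}=\{\lambda_i>x_{n-1}\text{ for all }i\}$. We use the following form of Lin's Positivstellensatz and convexity theorem.

\begin{thm}[Lin \cite{Lin2}]\label{lin}
Assume \eqref{roots}. Then $\Upsilon_k$ is a connected component of $\bigcap_{|J|=k}\{f_J>0\}$, the set $\Upsilon_0$ is convex, and $\overline{\Upsilon}_0\subset\Upsilon_1$.
\end{thm}

It follows that $K:=\overline\Upsilon_0=\Upsilon_1\cap\{f\ge0\}$, that $f=0$ on $\partial K$, and that some $f_i$ vanishes at each point of $\partial\Upsilon_1$. The top branch of \eqref{gis} is the equation $\lambda\in\partial K$.

Let $p_j=\frac{(n-j)!}{n!}p^{(j)}$, so that $f_J(t\one)=p_{|J|}(t)$ and $p_n=1$. For $j\le n-2$ the polynomial $p_j$ increases strictly on $[x_{j+1},\infty)$. Suppose that $x_a=\dots=x_b=\xi$ is a maximal block of equal roots, with $1\le a\le b\le n-1$. Then $p_j(\xi)>0$ for $j>b$, and
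\begin{equation}\label{block}
p_{a-1}(\xi)<0,\qquad p_j(\xi+s)=(d_j+o(1))\,s^{b-j+1}\quad(a\le j\le b,\ s\to0),
\end{equation}
with $d_j>0$.

\subsection{The Heat Flow of a Solution}\label{s:heat}
Our results are local. Near a point, $\omega=\ddb(|z|^2+O(|z|^3))$. By cutting off the error term at a small radius, we embed a neighborhood of the point isometrically in a torus with a K\"ahler metric. We extend $u$, $\chi$ and $h$ by cutoff functions.

So from now on $M$ is compact, and $u\in C^0(M)$ is a viscosity solution of \eqref{eq} on an open set $U$. We fix a closed coordinate ball $\overline B_R\subset U$ with $R\le1$. Constants may depend on these data and on $\sup|u|$. We identify $(1,1)$-forms with Hermitian endomorphisms by means of $\omega$.

Let $P_t$ be the heat semigroup of the Hodge Laplacian, normalized so that its generator on functions is $\tr\ddb$. Since $\omega$ is K\"ahler, $P_t$ commutes with $\ddb$ and with the trace. Put
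\[
u_t=P_tu,\qquad A_t=\chi+\ddb u_t .
\]

\begin{lem}\label{heat}
There are constants $C_1,C$ such that on $\overline B_R$ the function $w_t=u_t-u+C_1t$ is increasing in $t\in(0,2]$ and satisfies $t\le w_t\le C$. For $0<t\le1$,
\begin{equation}\label{heat1}
t|A_t|\le Cw_{2t},\qquad F(A_t,h)\ge-Cw_{2t}.
\end{equation}
\end{lem}

\begin{proof}
Work in a chart in $U$ with a smooth unitary frame. Each tangent plane of the concave function $F$ gives a linear elliptic inequality with smooth coefficients, and $u$ satisfies it in the viscosity sense. By \cite{Is} it then holds in the sense of distributions. Now $F$ is the infimum of its tangent planes. So if we mollify the matrix of $\chi_u$ in this frame, and mollify $h$ in the same way, the resulting pair satisfies $F\ge0$.

Take a cutoff $\zeta$ supported in $U$ and equal to $1$ near $\overline B_R$. Put $Y=\zeta\chi_u+(1-\zeta)C\omega$, where $C$ is so large that $F(C\one,\cdot)\ge0$. By concavity and a partition of unity, $(Y,h)$ is a weak limit of smooth pairs $(Y^j,h^j)$ with $F(Y^j,h^j)\ge0$ on $M$. By \eqref{trace} there is $C_0$ such that
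\[
\tr Y^j+C_0\ge1,\qquad |Y^j|\le C(\tr Y^j+C_0).
\]

The Feynman--Kac formula for forms \cite[Chapter 7]{Hs} gives $P_tY^j(z)=\mathbb E[Q_t\Pi_tY^j(z_t)]$. Here $z_t$ is Brownian motion from $z$, $\Pi_t$ is parallel transport back to $z$, and $|Q_t-\mathrm{Id}|\le Ct$. Parallel transport preserves eigenvalues, and $F$ is concave and Lipschitz. Jensen's inequality therefore gives $F(P_tY^j,P_th^j)\ge-CtP_t|Y^j|$. Let $j\to\infty$ and set $g_t=P_t(\tr Y+C_0)\ge1$. We obtain
\[
|P_tY|\le Cg_t,\qquad F(P_tY,P_th)\ge-Ctg_t .
\]

The current $\chi_u-Y$ vanishes near $\overline B_R$, and $\chi,h$ are smooth. Hence $A_t=P_tY+O(t)$ and $P_th=h+O(t)$ on $\overline B_R$. On this ball, therefore,
\[
|A_t|\le Cg_t,\qquad F(A_t,h)\ge-Ctg_t,\qquad \partial_tu_t=\tr A_t-\tr\chi\ge g_t-C_1
\]
for a suitable $C_1$. Thus $\partial_tw_t\ge g_t\ge1$. Finally, $g_t$ is a positive solution of the heat equation. The Li--Yau inequality gives $g_{t'}\ge cg_t$ for $t\le t'\le2t\le2$. So $w_{2t}\ge ctg_t$, which proves \eqref{heat1}.
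\end{proof}

\section{Ellipticity of the Equations}

Each of our equations has the form $\lambda\in\partial K_s$, where the set $\{(\lambda,s):\lambda\in K_s\}$ is convex. We take
\[
F(\lambda,s)=\sup\{t:\ \lambda-t\one\in K_s\}.
\]
This function is concave and symmetric, and it satisfies the identity in (F1). In each case $\partial K_s$ has a smooth defining function with positive partial derivatives. So $F$ is smooth, and on $\partial K_s$ the vector $(F_i)$ is the gradient of that function, normalized to have sum one.

\subsection{The dHYM Equation}

\begin{prop}\label{p:dhym}
Equation \eqref{dhym} is elliptic of order $2$ if $\theta$ ranges in a compact subinterval of $((n-2)\pi/2,n\pi/2)$, or if $n\ge3$ and $\theta=(n-2)\pi/2$.
\end{prop}

\begin{proof}
Put $\varphi_i=\arccot\lambda_i\in(0,\pi)$ and $v_i=\sin\varphi_i=(1+\lambda_i^2)^{-1/2}$. On the level set, $F_i=v_i^2/\sum_jv_j^2$. The critical set $\{\sum\varphi_i\le\pi\}$ is convex in every dimension \cite{Yu}.

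In the supercritical case let $s=\cot(n\pi/2-\theta)$. Then $\lambda\in K_s$ means that $\sum\varphi_i+\arccot(-s)\le\pi$. This is the critical set in $n+1$ variables, so it is convex in $(\lambda,s)$. We have $\lambda_i\ge s$, so (F2) holds with $\Gamma$ the closed orthant. Also $F_i\ge v_i^2/n$, which gives (F3). On $\partial K_s$ the largest $\varphi_i$ lies between $\frac1n\arccot s$ and $\arccot s$. Hence $\sum v_j^2\ge c$, and $\partial_sF$ is bounded.

In the critical case let $\Gamma$ be the closed G\aa rding cone $\overline\Gamma_{n-1}$. A vector with $e_1\ge\dots\ge e_n$ and $e_n<0$ belongs to $\Gamma$ exactly when $e_{n-1}>0$ and $\sum_{j<n}1/e_j\le1/|e_n|$. Superadditivity of the tangent on $[0,\pi/2)$ shows that the critical set lies in $\Gamma$. This is (F2).

For (F3), suppose that $\sum\varphi_i=\pi$ and $\varphi_1\le\dots\le\varphi_n$. Then $v_1\le\dots\le v_n\le(n-1)v_{n-1}$. Since $n\ge3$, we have $v_n\le\sin(\varphi_1+\varphi_{n-1})+\sum_{1<j<n-1}v_j$. Therefore
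\[
\sum_{j<n}v_j-v_n\ge v_1(1-\cos\varphi_{n-1})\ge\frac{v_1v_n^2}{2n^2}.
\]
Put $\epsilon=v_1^2v_n^2/(2n^3)$. Since $\sqrt{v_j^2-\epsilon}\ge v_j-\epsilon/v_1$, we get $\sum_{j<n}\sqrt{v_j^2-\epsilon}\ge v_n$.

We claim that $\sum v_j^2e_j\ge\epsilon\max_je_j$ for $e\in\Gamma$. By rearrangement we may assume $e_1\ge\dots\ge e_n$. The claim is clear if $e_n\ge0$. Otherwise the Cauchy--Schwarz inequality gives
\[
\sum_{j<n}(v_j^2-\epsilon)e_j\ge\Bigl(\sum_{j<n}\sqrt{v_j^2-\epsilon}\Bigr)^2|e_n|\ge v_n^2|e_n|,
\]
and the claim follows. Dividing by $\sum v_j^2\le nv_n^2$, we obtain $\sum F_je_j\ge cv_1^2|e|$.
\end{proof}

\subsection{The Hessian Equation}

\begin{prop}\label{p:hess}
For $k\ge2$ and $I\subset(0,\infty)$, the equation $\sigma_k(\lambda)^{1/k}=s$, $\lambda\in\Gamma_k$, is elliptic of order $k$.
\end{prop}

\begin{proof}
Take $\Gamma=\overline\Gamma_k$. Convexity, (F1) and (F2) follow from the concavity and homogeneity of $\sigma_k^{1/k}$. Let $\lambda\in\partial K_s$ and $0\ne e\in\Gamma$. By G\aa rding's theory \cite{Ga},
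\[
\sigma_k(\lambda-te)=\sigma_k(\lambda)\prod_{i=1}^k(1-ta_i),\qquad a_i\ge0,
\]
and $\lambda-te\in\Gamma_k$ for $0\le t<1/\max a_i$. Since $\sigma_1>0$ on $\Gamma_k$, we get $\max a_i\ge\sigma_1(e)/\sigma_1(\lambda)\ge c|e|/|\lambda|$. Thus $D\sigma_k(\lambda)\cdot e\ge c|e|/|\lambda|$, while $D\sigma_k(\lambda)\cdot\one\le C|\lambda|^{k-1}$.
\end{proof}

\subsection{General Inverse $\sigma_k$ Equations}
The following lemma bounds from below the distance between the solution set and the boundary of the $C$-subsolution cone $\Upsilon_1$.

\begin{lem}\label{gap}
Assume \eqref{roots}. There is $c>0$ such that, for all large $\Lambda$, every $\lambda\in K$ with $\max\lambda_i\le\Lambda$ satisfies $\lambda-c\Lambda^{-\nu}\one\in\overline\Upsilon_1$.
\end{lem}

\begin{proof}
The set $K_\Lambda=K\cap\{\max\lambda_i\le\Lambda\}$ is compact and lies in $\Upsilon_1$. Let $m>0$ be the largest number with $K_\Lambda-m\one\subset\overline\Upsilon_1$. The function $g(\lambda)=f_1(\lambda-m\one)$ is nonnegative on $K_\Lambda$. By Theorem~\ref{lin} and symmetry, it has a zero there. Choose a zero $\lambda\in K_\Lambda$ for which $\sum\lambda_i$ is maximal. Since $g$ does not depend on $\lambda_1$, we have $\lambda_1=\Lambda$.

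We first reduce to two eigenvalues, by a standard argument for symmetric multi-affine polynomials. Suppose that $\lambda_i\ne\lambda_j$ and both are less than $\Lambda$. Their sum and product are local coordinates in these two variables, and $f,g$ are affine in these coordinates. The coefficient of the product in $f$ is $f_{ij}>0$. So there is a short segment through $\lambda$, parametrized by the sum, on which $f$ is constant. It lies in $K_\Lambda$. On it $g$ is affine and nonnegative with an interior zero, so $g$ vanishes identically. This contradicts maximality. Hence, after a permutation,
\[
\lambda=(\underbrace{\Lambda,\dots,\Lambda}_{k},t,\dots,t),\qquad k\ge1 .
\]

Suppose the lemma is false. Then $m\Lambda^\nu\to0$ along a sequence $\Lambda\to\infty$, and we may assume that $k$ is fixed. We have $k<n$, because $(\Lambda-m)\one\in\Upsilon_1$. Put $D=\Lambda-t$ and $t'=t-m$. Expanding at the diagonal gives
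\begin{equation}\label{two}
0\le f(\lambda)=\sum_{j=0}^k\binom kjD^jp_j(t),\qquad
0=Dg(\lambda)=\sum_{j=1}^k\binom{k-1}{j-1}D^jp_j(t').
\end{equation}
Since $\lambda-m\one\in\overline\Upsilon_1$, we have $p_j(t')\ge0$ for all $j\ge k$. By downward induction on $j$ this gives $t'\ge x_k$. The second relation in \eqref{two} forces $t'\le x_1$. So $D/\Lambda\to1$ and $p_k(t')=O(1/D)$. Consequently $t$ and $t'$ tend to $\xi:=x_k$.

Let $x_a=\dots=x_b$ be the maximal block containing $x_k$. Put $s=t-\xi$ and $s'=t'-\xi$. By \eqref{block}, the terms of \eqref{two} with $a\le j<k$ are negligible compared with the term $j=k$. Hence
\begin{align*}
(d_k+o(1))D^{k-a+1}s^{b-k+1}&\ge\tbinom k{a-1}|p_{a-1}(\xi)|+o(1),\\
(d_k+o(1))D^{k-a+1}(s')^{b-k+1}&=\tbinom{k-1}{a-2}|p_{a-1}(\xi)|+o(1),
\end{align*}
where $\binom{k-1}{-1}=0$. The first binomial coefficient is strictly larger than the second. Therefore
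\[
m=s-s'\ge cD^{-(k-a+1)/(b-k+1)}\ge c'\Lambda^{-\nu},
\]
a contradiction.
\end{proof}

\begin{prop}\label{p:gis}
Under \eqref{roots}, equation \eqref{gis} is elliptic of order $\nu+1$.
\end{prop}

\begin{proof}
Here $I$ is a point and $\Gamma$ is the closed orthant. Convexity and (F2) follow from Theorem~\ref{lin}. Let $\lambda\in\partial K$ and $\Lambda=C+|\lambda|$. By Lemma~\ref{gap}, $f_i$ stays nonnegative when $\lambda_j$ is lowered by $c\Lambda^{-\nu}$. This says that $f_{ij}\le C\Lambda^\nu f_i$ for $j\ne i$. By symmetry of $f$,
\[
f_j=f_i+(\lambda_i-\lambda_j)f_{ij}\le C\Lambda^{\nu+1}f_i .
\]
So $F_i=f_i/\sum_jf_j\ge c\Lambda^{-\nu-1}$.
\end{proof}

\section{A Priori Estimates}

In this section $F$ is elliptic of order $q$, and we keep the setting of Section~\ref{s:heat}. Put
\[
\alpha=1-\frac2q,\qquad\beta=\frac{1+\alpha}2=1-\frac1q ,
\]
and assume $u\in c^{1,\alpha}(M)$. The standard bound $|P_tv-v|\le Ct^\beta\|v\|_{C^{1,\alpha}}$ holds for $t\le1$, and $|P_tv-v|=O(t)$ for smooth $v$. It follows that
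\begin{equation}\label{little}
\sup_M|w_t|=o(t^\beta)\qquad(t\to0),
\end{equation}
uniformly for $u$ in a compact subset of $c^{1,\alpha}(M)$. This is the only way the regularity hypothesis enters.

\subsection{The $C^2$ Estimates}
The next proposition uses the heat flow at time $\tau$ as a barrier to improve a bound on $w_t$.

\begin{prop}\label{key}
There is a constant $C_2\ge1$ with the following property. Let $D\subset\overline B_R$ be a closed coordinate ball with center $z_0$ and radius $\rho$. Let $\delta,\tau,T\in(0,1/2]$, $\epsilon>0$ and $\Lambda=\epsilon/\tau$. Let $m(t)=at+bt^\beta$ with $a\ge0$ and $b>0$. Suppose that on $D$
\[
w_{2\tau}\le\epsilon,\qquad w_t\le m(t)\quad\text{for }0<t\le2T,
\]
and that
\begin{equation}\label{cond}
C_2\,\epsilon\Lambda^{q-1}\le\delta\rho^2,\qquad \frac{m(T)}T\ge\frac{C_2\Lambda^q}{(\delta\rho)^2}.
\end{equation}
Then $w_t(z_0)\le\delta m(t)$ for $0<t\le T$.
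\end{prop}

\begin{proof}
Note that $\Lambda\ge1$, since $w_{2\tau}\ge2\tau$. Suppose the conclusion fails. On $D\times(0,T]$ consider
\[
\Psi(z,t)=\frac{w_t(z)}{m(t)}+\frac{\delta}{2\epsilon}\,w_\tau(z)-\eta(z),\qquad \eta=\frac{2|z-z_0|^2}{\rho^2}.
\]
The middle term lies in $[0,\delta/2]$, and $\sup\Psi>\delta$. On $\partial D$ we have $\Psi<0$. By \eqref{little}, $\Psi\le\delta/2+o(1)$ as $t\to0$. So $\Psi$ attains its maximum at a point $(\bar z,\bar t)$ with $\bar z$ in the interior of $D$. From now on everything is evaluated at $\bar z$, and we omit $h(\bar z)$ from the notation. Put $\bar m=m(\bar t)$ and $A=A_{\bar t}$. Then $w_{\bar t}\ge\delta\bar m/2$, and in particular $\bar m\le C/\delta$.

\smallskip
\emph{Variation in $t$.} We have $\partial_t(w_t/m)\ge0$ at $\bar t$, including when $\bar t=T$. Also $tm'\ge m/2$, and $m(t)/t$ is decreasing. Hence
\begin{equation}\label{low}
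\tr A+C\ge\partial_tw_t\big|_{\bar t}\ge\frac{w_{\bar t}}{2\bar t}\ge\frac{\delta\,m(T)}{4T}.
\end{equation}

\emph{Variation in $z$.} Put $\mu=\delta/(2\epsilon)$. Up to an additive constant, the smooth function
\[
\phi=\frac{\bar m^{-1}u_{\bar t}+\mu u_\tau-\eta}{\bar m^{-1}+\mu}
\]
touches $u$ from below at $\bar z$. So $F(\chi_\phi)\le0$. Let $\ell$ be the affine function tangent to $F$ at $\chi_\phi$, and let $L$ be its linear part. Then $\ell\ge F$, and $L$ is positive with trace one. The inequality $\ell(\chi_\phi)\le0$ reads
\[
\bar m^{-1}\ell(A)+\mu\,\ell(A_\tau)\le L(\ddb\eta)\le C\rho^{-2}.
\]
By Lemma~\ref{heat}, $F(A)\ge-Cm(2\bar t)\ge-2C\bar m$ and $F(A_\tau)\ge-C\epsilon$. So both terms on the left are at least $-C$, and each of them is at most $C\rho^{-2}$. That is,
\begin{equation}\label{both}
\ell(A)\le\frac{C}{\delta\rho^2},\qquad \ell(A_\tau)\le\frac{C\epsilon}{\delta\rho^2}.
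\end{equation}

\emph{The barrier.} By Lemma~\ref{heat}, $|A_\tau|\le C\Lambda$. Let $E\in\Gamma$ with $|E|=1$. Integrating \eqref{ell} along a segment, we get
\begin{equation}\label{sub}
\ell(A_\tau)+\Lambda L(E)\ge F(A_\tau+\Lambda E)\ge-C\epsilon+c\Lambda^{1-q}.
\end{equation}
If $C_2$ is large, then \eqref{both} and the first inequality in \eqref{cond} give $L(E)\ge\frac c2\Lambda^{-q}$.

Since $F(A)\ge-Cw_{2\bar t}\ge-C$, conditions (F1) and (F2) give $A+C'\one\in\Gamma$ for a constant $C'$. Therefore
\[
\frac c2\Lambda^{-q}|A+C'\one|\le L(A+C'\one)=\ell(A)-\ell(-C'\one)\le\ell(A)-F(-C'\one)\le\frac C{\delta\rho^2}.
\]
Together with \eqref{low}, this yields $m(T)/T\le C\Lambda^q/(\delta\rho)^2$, with $C$ independent of $C_2$. For large $C_2$ this contradicts \eqref{cond}.
\end{proof}

\begin{rmk}
The last inequality in \eqref{sub}, with $E$ of rank one, is a quantitative $C$-subsolution property of $u_\tau$. It replaces the global subsolution used in \cite{CJY,Lin1}.
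\end{rmk}

\begin{thm}\label{C2}
The current $\ddb u$ is bounded on $B_{R/2}$. The bound depends only on the data, on $\sup|u|$, and on the rate of convergence in \eqref{little}.
\end{thm}

\begin{proof}
Put $N=3q$, $\delta=1/(4N)$ and $\rho_k=\delta^kR/8$. Define $\gamma_k=\delta^k\gamma_0$, where $2^{q-1}C_2\gamma_0^q=\delta\rho_0^2$. By \eqref{little} there is $t_0\le\delta/2$ such that $w_t\le\gamma_0t^\beta$ for $t\le t_0$. Put $t_{k+1}=t_k^N$.

We will apply Proposition~\ref{key} with $\tau=t_k/2$, $\epsilon=\gamma_kt_k^\beta$ and $\rho=\rho_k$. Since $\beta=1-1/q$ and $q\ge2$, these choices give
\begin{equation}\label{par}
C_2\,\epsilon\Lambda^{q-1}=2^{q-1}C_2\gamma_k^q\le\delta\rho_k^2,\qquad C_2\Lambda^q\le\frac{2\delta\rho_k^2}{t_k}.
\end{equation}

\emph{Step 1.} Let $R_k=R-\sum_{i<k}\rho_i\ge3R/4$. We claim that
\begin{equation}\label{ind}
w_t\le\gamma_kt^\beta\quad\text{on }\overline B_{R_k},\quad\text{for }0<t\le t_k .
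\end{equation}
This holds for $k=0$. Assume it for $k$. Since $w_{t_k}\ge t_k$, we have $\gamma_k\ge t_k$. Take $m(t)=\gamma_kt^\beta$ and $T=t_{k+1}$. Then
\[
\frac{m(T)}T=\gamma_kt_k^{-3}\ge t_k^{-2}\ge\frac2{\delta t_k}.
\]
So \eqref{cond} follows from \eqref{par}. Proposition~\ref{key}, applied at every $z_0\in\overline B_{R_{k+1}}$, gives \eqref{ind} for $k+1$.

\smallskip
\emph{Step 2.} Fix $\kappa>0$. For $r\le3R/4$ define
\[
S(r)=\sup\Bigl\{\frac{w_t(z)}{t+\kappa t^\beta}:\ z\in\overline B_r,\ 0<t\le1\Bigr\}.
\]
This is finite by \eqref{little}. Suppose that $r+\rho_k\le3R/4$ and $S(r+\rho_k)\ge1/t_k$. We apply Proposition~\ref{key} with $m(t)=S(r+\rho_k)(t+\kappa t^\beta)$, with $T=1/2$, and with $1/2$ in place of $\delta$. Its hypotheses follow from \eqref{par} and \eqref{ind}. We get $w_t\le m(t)/2$ on $\overline B_r$ for $t\le1/2$. For $t\ge1/2$ we have $w_t\le Ct$. Whether or not $S(r+\rho_k)\ge1/t_k$, we conclude that
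\[
S(r)\le\tfrac12S(r+\rho_k)+C/t_k ,
\]
with $C$ independent of $k$ and $\kappa$.

Starting from $r=R/2$, use this inequality $(2N)^k$ times for each $k=0,1,2,\dots$ in turn. The radius increases in total by $\sum(2N)^k\rho_k=R/4$. With $J_k=\sum_{i<k}(2N)^i$, and because $S(3R/4)<\infty$, we obtain
\[
S(R/2)\le2C\sum_{k\ge0}2^{-J_k}\,t_0^{-N^k}<\infty .
\]
The bound does not depend on $\kappa$. Letting $\kappa\to0$ gives $w_t\le Ct$ on $B_{R/2}$. By \eqref{heat1}, $|A_t|\le C$ there for $t\le1/2$. Now let $t\to0$.
\end{proof}

\subsection{Higher Order Estimates}

\begin{thm}\label{main}
Let $F$ be elliptic of order $q$. On any K\"ahler manifold, every viscosity solution of \eqref{eq} of class $c^{1,1-2/q}$ is smooth. A family of such solutions which is locally precompact in $c^{1,1-2/q}$ is locally bounded in $C^j$ for every $j$.
\end{thm}

\begin{proof}
By Theorem~\ref{C2}, $|\chi_u|\le C_3$ on $B_{R/2}$. So $u\in W^{2,p}_{\mathrm{loc}}$ for all finite $p$, and \eqref{eq} holds almost everywhere. Following \cite{Wa,TWWY}, we pass to a uniformly elliptic real equation. Let
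\[
\widetilde F(A,s)=\inf_{|P|\le C_3}\bigl(F(P,s)+DF(P,s)(A-P)\bigr).
\]
This function agrees with $F$ for $|A|\le C_3$. In coordinates, $\widetilde F(\omega^{-1}\chi_u,h)=G(D^2u,z)$, where $G$ is concave and uniformly elliptic in the real Hessian. Moreover $|G(H,z)-G(H,z')|\le C(1+|H|)|z-z'|$.

By Bony's maximum principle, $u$ is a viscosity solution of $G=0$. The Evans--Krylov theorem and Caffarelli's perturbation theorem \cite[Theorems 6.6 and 8.1]{CC} give an interior $C^{2,\gamma}$ estimate for some $\gamma>0$. Schauder theory, applied to the smooth equation \eqref{eq}, gives the remaining estimates.
\end{proof}

\section{Regularity Results and Singular Solutions}

Theorems~\ref{A}(a), \ref{B}(a) and \ref{C} follow from Theorem~\ref{main}, together with Propositions~\ref{p:dhym}, \ref{p:gis} and \ref{p:hess} respectively. In the remaining case $n=2$, $\theta=0$, equation \eqref{dhym} is the Poisson equation $\tr\chi_u=0$.

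\begin{proof}[Proof of Corollary~\ref{D}]
Subtract an affine function so that $u(0)=0$ and $du(0)=0$. The functions $R^{-2}u(Rz)$ solve the same equation and are bounded in $C^{1,\alpha}(B_1)$. By Theorem~\ref{A}(a), $|D^3u|\le C/R$ on $B_{R/2}$. Let $R\to\infty$.
\end{proof}

In the rest of this section $\omega=\ddb|z|^2$ and $\chi=0$.

\subsection{The dHYM Equation}

\begin{proof}[Proof of Theorem~\ref{A}(b)]
Choose $\vartheta\in(0,\pi)$ and real numbers $a_3,\dots,a_n$ with $\theta=\pi-\vartheta+\sum\arctan a_j$. We use the two-dimensional example of \cite{Bl,He} and set
\[
u=\cot\vartheta\,(|z_1|^2+|z_2|^2)+2\csc\vartheta\,|z_1|(1+|z_2|^2)+\sum_{j\ge3}a_j|z_j|^2 .
\]
Where $z_1\ne0$, the eigenvalues of the first $2\times2$ block exceed $\cot\vartheta$ and satisfy
\[
(\lambda_1-\cot\vartheta)(\lambda_2-\cot\vartheta)=\csc^2\vartheta .
\]
Hence $\arccot\lambda_1+\arccot\lambda_2=\vartheta$, and \eqref{dhym} holds.

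At a point of $\{z_1=0\}$ no smooth function touches $u$ from above. If $\phi$ touches $u$ from below, then its complex Hessian along this hyperplane is at most $\operatorname{diag}(\cot\vartheta,a_3,\dots,a_n)$. By interlacing, the phase of $\phi$ is less than $\pi/2+(\pi/2-\vartheta)+\sum\arctan a_j=\theta$. So $u$ is a viscosity solution.
\end{proof}

\subsection{General Inverse $\sigma_k$ Equations}

\begin{proof}[Proof of Theorem~\ref{B}(b)]
Let $x_a=\dots=x_b=\xi$ be a block of length $b-a+1=\nu$. Put
\[
z'=(z_1,\dots,z_b),\qquad y=|z'|^{2/(\nu+1)},\qquad r=z_n+\bar z_n .
\]
We look for a solution of the form
\[
u=\xi|z|^2+y^\nu G(y,r),
\]
with $G$ real analytic near the origin and $G(0,0)=1$. Note that $y^\nu=|z'|^{1+\alpha}$. So $u$ has exactly the regularity stated in the theorem.

\smallskip
\emph{The equation.} Let $H$ be the complex Hessian of $y^\nu G$, and let $\mathcal D=(\nu+y\partial_y)/(\nu+1)$. By symmetry it suffices to compute where $z'=(|z'|,0,\dots,0)\neq0$. There the nonzero entries of $H$ are
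\[
H_{1\bar1}=\frac{\mathcal D^2G}y,\quad H_{j\bar j}=\frac{\mathcal DG}y\ \ (2\le j\le b),\quad H_{1\bar n}=H_{n\bar1}=y^{\frac{\nu-1}2}\mathcal DG_r,\quad H_{n\bar n}=y^\nu G_{rr}.
\]
Expanding $f$ at $\xi\one$ and using \eqref{block}, the equation $f=0$ becomes
\[
p_{b+1}(\xi)\sigma_{b+1}(H)+\sum_{j\le a-1}p_j(\xi)\sigma_j(H)=0 .
\]
We multiply by $y^{a-1}=y^{b-\nu}$ and obtain
\[
p_{b+1}(\xi)(\mathcal DG)^{b-1}\bigl(\mathcal D^2G\,G_{rr}-(\mathcal DG_r)^2\bigr)
+p_{a-1}(\xi)\,\sigma_{a-1}(\mathcal D^2G,\mathcal DG,\dots,\mathcal DG)+yQ=0 .
\]
Here $\sigma_{a-1}$ has $b$ arguments, and $Q$ is a polynomial in $y,\mathcal DG,\mathcal D^2G,\mathcal DG_r,G_{rr}$ which is affine in $G_{rr}$.

Prescribe $G(y,0)=1$ and $G_r(y,0)=0$. Then $\mathcal DG$ and $\mathcal D^2G$ are positive at the origin, so the equation can be solved for $G_{rr}$ nearby. The Cauchy--Kowalevski theorem gives an analytic solution $G$. Since $p_{a-1}(\xi)<0<p_{b+1}(\xi)$, we have $G_{rr}(0,0)>0$. Near the origin and for $z'\ne0$, the matrix $H$ therefore has eigenvalues $\mu_1,\dots,\mu_b$ comparable to $1/y$ and one eigenvalue $\mu_{b+1}$ comparable to $y^\nu$. The other eigenvalues vanish.

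\smallskip
\emph{The branch.} Replace $\mu_{b+1}$ by $1$ for the moment. For every $J$ we have
\[
f_J(\xi\one+\mu)=\sum_{J'\subset\{1,\dots,b+1\}\setminus J}p_{|J|+|J'|}(\xi)\prod_{i\in J'}\mu_i .
\]
The term with the largest $J'$ is at least $cy^{|J|-b}$. A negative term has $|J|+|J'|\le a-1$, so it is $O(y^{|J|-a+1})$. Since $a-1<b$, the point lies in $\Upsilon_0$ for small $y$.

Now decrease $\mu_{b+1}$ from $1$. The point reaches $\partial K$ at a zero of $f$. As $f$ is affine and nonconstant in $\mu_{b+1}$, this zero is the original value of $\mu_{b+1}$. So $u$ solves the equation on the top branch wherever $z'\ne0$.

\smallskip
\emph{The singular set.} At a point of $\{z'=0\}$ no smooth function touches $u$ from above, because $1+\alpha<2$. Suppose $\phi$ touches $u$ from below. Since $u=\xi|z|^2$ on $\{z'=0\}$, the complex Hessian of $\phi$ has $n-b$ eigenvalues that are at most $\xi$. If its eigenvalue vector were in $\Upsilon_0$, it would stay there after we raise these eigenvalues to $\xi$. But at the resulting point $f_J=p_b(\xi)=0$, where $J$ indexes the other $b$ eigenvalues. This is a contradiction. Hence $u$ is a viscosity solution, and it is not smooth.
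\end{proof}

\end{document}
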